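\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\sX}{\mathcal X}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sC}{\mathcal C}
\newcommand{\Fl}{\mathcal F_{\rm loc}}
\newcommand{\bR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Sharp stability of EHI for $p$-energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

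\begin{abstract}
For every $p\in(1,\infty)$ we prove that the elliptic Harnack inequality survives bounded perturbations of a strongly local regular $p$-energy on a locally compact doubling metric space, complete or not. A perturbation with ellipticity ratio $K$ has Harnack constant at most $\exp(CK^{1/p})$, and the exponent $1/p$ is optimal. The inequality also passes to all quasiminimizers. We characterize it by local irreducibility together with a doubling condition and a Poincar\'e inequality for capacities.
\end{abstract}

\section{Introduction}\label{S:1}

Consider a local energy functional $\sE$, homogeneous of degree $p\in(1,\infty)$, on a metric measure space $(\sX,d,m)$. The basic example is $\sE(f)=\int|\nabla f|^p\,dx$ on $\bR^n$. Local minimizers of $\sE$ are called \emph{harmonic}. The \emph{elliptic Harnack inequality} (EHI) asks for constants $C_H>1$ and $\delta_H\in(0,1)$ such that
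\begin{equation}\label{e:ehi}
\sup_{B(x,\delta_H r)}h\le C_H\inf_{B(x,\delta_H r)}h
\end{equation}
for all non-negative harmonic functions $h$ on $B(x,r)$. It is \emph{stable} if it is inherited by every energy $\sE'$ with $\sE\le\sE'\le K\sE$. For the Euclidean energy this is due to Moser \cite{Mo1} when $p=2$ and to Serrin \cite{Se} for general $p$. Bombieri and Giusti \cite{BG} showed that for $p=2$ the new Harnack constant is at most $\exp(C\sqrt K)$. DiBenedetto and Trudinger \cite{DT} extended the inequality to quasiminimizers, and Kinnunen and Shanmugalingam \cite{KS} did so on metric spaces with volume doubling and a Poincar\'e inequality.

Stability is much harder when nothing is known about the space beyond the EHI itself. For $p=2$, after a conditional result of Bass \cite{Bas}, it was proved by Barlow and Murugan \cite{BM} for length spaces with some local regularity. Barlow, Chen and Murugan \cite[Theorem 1.3]{BCM} then proved it for all strongly local regular Dirichlet forms on complete doubling metric spaces. Both proofs estimate Green functions, change the measure and the metric, and appeal to the theory of cutoff Sobolev inequalities. They depend on linearity.

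For $p\ne2$ the closest result we know is due to Yang \cite{Y}. He shows that the EHI together with two-sided capacity bounds is equivalent to a Poincar\'e and a cutoff Sobolev inequality, which gives stability within the class of spaces he treats. Besides the capacity bounds, he assumes volume doubling, a chain condition, positivity of the bottom of the spectrum, lower semicontinuity of superharmonic functions, and either linear local connectedness or a Harnack inequality on annuli. Eriksson-Bique \cite{EB} has shown, for all $p$, that the cutoff Sobolev inequality follows from volume doubling, the Poincar\'e inequality and an upper capacity bound.

\smallskip
We improve on these results in three ways.
\begin{description}
\item{(i)} Stability is proved for all $p\in(1,\infty)$, with metric doubling as the only geometric hypothesis. Completeness is not needed, and the energy need not be smooth or strictly convex.
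\item{(ii)} We find the optimal dependence of the Harnack constant on $K$, and we show that the EHI for minimizers implies the EHI for quasiminimizers. To our knowledge the bound in $K$ is new in this generality even for $p=2$.
\item{(iii)} We characterize the EHI by conditions which involve no volume estimate and no auxiliary measure, metric or scale function.
\end{description}

\begin{definition}
We call $(\sX,d)$ \emph{doubling}, with constant $N_{\sX}$, if each ball can be covered by $N_{\sX}$ balls of half its radius.
\end{definition}

The terms in our main theorem are defined in Definitions \ref{D:pmmd}--\ref{D:ehi}. The $p$-MMD spaces are the regular local $p$-Dirichlet spaces of Eriksson-Bique and Murugan \cite{EM}. They include all strongly local regular Dirichlet forms, with $p=2$.

\begin{theorem}\label{T:main}
Let $1<p<\infty$, and let $(\sX,d,m,\sE,\sF)$ be a $p$-MMD space which satisfies the EHI, with $(\sX,d)$ doubling. There are $\delta\in(0,1)$ and $C,a>0$, depending only on $p,N_{\sX},C_H,\delta_H$, such that the following hold.
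\begin{enumerate}[\rm(a)]
\item If $(\sX,d,m,\sE',\sF)$ is a $p$-MMD space and, for some $K\ge1$,
\[
\sE(f)\le\sE'(f)\le K\sE(f)\quad\text{for all }f\in\sF,
\]
then it satisfies the EHI with constants $\delta$ and $\exp(CK^{1/p})$.
\item If $u\ge0$ is a $Q$-quasiminimizer of $\sE$ in an admissible ball $B(x,r)$, then
\[
\sup_{B(x,\delta r)}u\le\exp(CQ^{a})\inf_{B(x,\delta r)}u .
\]
\end{enumerate}
\end{theorem}

Multiplying an energy by a constant does not change its harmonic functions. So for $p=2$ and complete $\sX$, part (a) contains \cite[Theorem 1.3]{BCM}. The theorem also covers the small scale version of the EHI, whose stability is outlined in \cite[Remark 7.12]{BCM}. The exponent $1/p$ cannot be lowered (Example \ref{E:sharp}). We make no claim that $a$ is optimal, and some hypothesis on the metric is necessary by \cite[Example 8.1]{BCM}.

Part (b) applies to equations that do not come from an energy.

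\begin{corollary}\label{C:mfd}
Let $M$ be a Riemannian manifold with doubling distance, on which the $p$-Laplacian satisfies the EHI. Let $\mathcal A:TM\to TM$ be a fibre preserving Borel map with $\langle\mathcal A(\xi),\xi\rangle\ge|\xi|^p$ and $|\mathcal A(\xi)|\le K|\xi|^{p-1}$. Then bounded non-negative weak solutions of $\operatorname{div}\mathcal A(\nabla u)=0$ satisfy the EHI.
\end{corollary}

When $p=2$ and $M$ is complete, doubling follows from the EHI by \cite[Theorem 5.4]{BCM}. On complete manifolds we thus extend \cite[Corollary 1.5]{BCM} to non-symmetric and nonlinear coefficients.

Theorem \ref{T:main} rests on the characterization in Theorem \ref{T:char}: the EHI is equivalent to capacity doubling, a capacitary Poincar\'e inequality, and local irreducibility. This is an elliptic counterpart of the description of the parabolic Harnack inequality by Grigor'yan \cite{Gr} and Saloff-Coste \cite{Sal}. The main new step is a version of De Giorgi's iteration \cite{DG} in which level sets are measured by capacity. The capacity of a small set is almost additive over disjoint shells, so one shell out of $N$ carries about $1/N$ of it. This gain replaces both the Sobolev and the cutoff Sobolev inequality.

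Several other ingredients are adapted from earlier work. Capacitary inequalities and truncation go back to Maz'ya \cite{Maz}, and a comparison of conductances between balls was proposed in connection with the EHI by Barlow \cite{Bar}. Elenius and Kinnunen \cite{EK} and Yang \cite{Y} obtain Poincar\'e inequalities by harmonic replacement, as we do in Proposition \ref{P:CP}. Proposition \ref{P:abs} is a weighted supremum argument of the kind used by Krylov and Safonov \cite{KrS}. Our treatment of $\log u$ in Section \ref{S:5} is modelled on \cite{BG,Mo2}.

Section \ref{S:2} contains the definitions and the calculus we need. In Section \ref{S:3} we derive the capacity conditions from the EHI, and in Section \ref{S:4} we show that they imply the Harnack inequality for quasiminimizers. Section \ref{S:5} gives the sharp constant and completes the proofs. Two examples are in Section \ref{S:6}.

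\section{Preliminaries}\label{S:2}

Throughout, $(\sX,d)$ is a locally compact separable metric space, $m$ is a Radon measure with full support, and $1<p<\infty$. Relations between functions hold $m$-a.e., and $\sup$ and $\inf$ of functions are essential. Balls are open and come with a centre and a radius, and $tB(x,r)=B(x,tr)$. We write $V\Subset U$ if $V$ is open and $\overline V$ is a compact subset of $U$.

\begin{definition}[\cite{EM}]\label{D:pmmd}
Let $\sF$ be a linear subspace of $L^p(m)$. For $f\in\sF$ let $\Gamma(f)$ be a finite Borel measure, and put $\sE(f)=\Gamma(f)(\sX)$. We call $(\sX,d,m,\sE,\sF)$ a \emph{$p$-MMD space} if the following hold.
\begin{enumerate}[({A}1)]
\item For each Borel set $S$, $\Gamma(\cdot)(S)^{1/p}$ is a seminorm. The norm $\|f\|_{L^p}+\sE(f)^{1/p}$ on $\sF$ is complete.
\item If $\psi$ is $L$-Lipschitz and $\psi(0)=0$, then $\psi(f)\in\sF$ and $\Gamma(\psi(f))\le L^p\Gamma(f)$.
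\item If $f$ is constant on an open set $U$, then $\Gamma(f)(U)=0$.
\item If $f_n\to f$ in $L^p$ and $\sup_n\sE(f_n)<\infty$, then $f\in\sF$ and $\Gamma(f)(S)\le\liminf_n\Gamma(f_n)(S)$ for each Borel set $S$.
\item $\sC:=\sF\cap C_c(\sX)$ is dense in $\sF$, and uniformly dense in $C_c(\sX)$.
\end{enumerate}
\end{definition}

For a strongly local regular Dirichlet form, $\Gamma(f)$ is the energy measure. Sobolev spaces defined by upper gradients and self-similar energies on fractals are discussed in \cite{EM}.

For $U$ open, $\Fl(U)$ consists of the functions which agree on each $V\Subset U$ with a member of $\sF$. By (A1) and (A3), $\Gamma(u)$ is a well defined Radon measure on $U$ for such $u$. Constants belong to $\Fl(U)$, so (A2) holds there without the condition $\psi(0)=0$.

\begin{definition}\label{D:qm}
Let $Q\ge1$. A bounded function $u\in\Fl(U)$ is a \emph{$Q$-quasiminimizer} in $U$ if
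\[
\Gamma(u)(\supp\vp)\le Q\,\Gamma(u+\vp)(\supp\vp)\quad\text{for all }\vp\in\sF\cap C_c(U).
\]
It is a \emph{$Q$-quasisuperminimizer} if this holds for all such $\vp\ge0$. A $1$-quasiminimizer is called \emph{harmonic}.
\end{definition}

If $u$ is a $Q$-quasiminimizer, so is $\alpha u+\alpha'$ for all real $\alpha,\alpha'$. For Dirichlet forms our harmonic functions are the bounded harmonic functions of \cite{BCM}; see \cite[Proposition 2.9]{BCM}.

\begin{definition}\label{D:ehi}
Fix $R_0\in(0,\infty]$. The ball $B(x,r)$ is \emph{admissible} if $r<R_0$ and $B(x,r')$ is relatively compact for some $r'>r$. The \emph{EHI} holds if \eqref{e:ehi} is valid for every admissible $B(x,r)$ and every non-negative harmonic function $h$ in it.
\end{definition}

The choices $R_0=\infty$ and $R_0=1$ give the EHI and the ${\rm EHI}_{\rm loc}$ of \cite[Definition 4.1]{BCM}. No constant below depends on $R_0$. If $B(x,r)$ is admissible and $d(x,y)+s\le r$, then $B(y,s)$ is admissible.

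We shall not need quasi-continuous versions. The next lemma takes their place.

\begin{lemma}\label{L:calc}
Let $U$ be open, $f,g\in\sF$, $u\in\Fl(U)$ and $t\in\bR$.
\begin{enumerate}[\rm(a)]
\item For compact $S\subset U$ there is $\chi\in\sF\cap C_c(U)$ with $0\le\chi\le1$ and $\chi=1$ near $S$ (a \emph{cutoff for $S$ in $U$}). If $u$ is bounded and vanishes off $S$, then its extension by zero lies in $\sF$.
\item If $u$ is continuous, then $\Gamma(u)(\{u=t\})=0$.
\item $\Gamma(f\vee g)+\Gamma(f\wedge g)\le\Gamma(f)+\Gamma(g)$.
\item If $f_n\to f$ in $\sF$ and $f\le g$, then $f_n\wedge g\to f$ in $\sF$. Likewise $f_n\vee g\to f$ if $f\ge g$.
\item $\Gamma(u)\le\Gamma(u\wedge t)+\Gamma(u\vee t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A2), $\sF$ is a lattice.

(a) Cutoffs exist by (A5) and (A2). If $|u|\le M$ on $\supp\chi$, then $u_\chi=(u\wedge M\chi)\vee(-M\chi)$, extended by zero, lies in $\sF$ and equals $u$ where $\chi=1$. This gives the second claim.

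(b) Passing to $u_\chi$, we may take $u\in\sC$. Let $\psi_\eps(s)=\int_0^s1_{\{|\tau-t|>\eps\}}d\tau$. Then $\psi_\eps(u)\to u$ in $L^p$, and $\psi_\eps(u)$ is constant on the open set $\{|u-t|<\eps\}$. Apply (A2)--(A4).

(c) Let $f,g\in\sC$. Equality holds on $\{f\ne g\}$ by (A3), and on $\{f=g\}$ all four measures coincide by (b) and (A1). The general case follows from (A5) and (A4).

(d) Put $h_n=f_n-g$, which converges to $h=f-g\le0$. By (c), $\sE((h_n)_+)\le\sE(h_n)-\sE(h_n\wedge0)$. As $h_n\wedge0\to h$ in $L^p$, (A4) shows that $(h_n)_+\to0$ in $\sF$. Finally $f_n\wedge g=f_n-(h_n)_+$.

(e) The claim is local, so we may take $u=f\in\sF$ and $t=0$. Let $f_n\in\sC$ converge to $f$. On the open set $O_n=\{f_n>0\}$ we have $f_-=f_-\wedge|f_n-f|$, so $\Gamma(f_-)(O_n)\to0$ by (d). Since $f_n=f_+-f_-+(f_n-f)$, we get $\limsup_n\Gamma(f_n)(S\cap O_n)\le\Gamma(f_+)(S)$ for each Borel set $S$. Add the corresponding bound on $\{f_n<0\}$ and use (b).
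\end{proof}

For Dirichlet forms the following is Le Jan's domination principle \cite{LJ}. Sawtooth functions are used in a similar way by Sasaya \cite{Sas}.

\begin{lemma}\label{L:dom}
If two $p$-MMD spaces with the same $(\sX,d,m,\sF)$ satisfy $\sE\le\sE'\le K\sE$, then $\Gamma(f)\le\Gamma'(f)\le K\Gamma(f)$ for all $f\in\sF$.
\end{lemma}

\begin{proof}
By density we may take $f\in\sC$. Let $\chi$ be a cutoff, $T_n(t)=\operatorname{dist}(t,n^{-1}\mathbb Z)$ and $f_n=T_n(f)\wedge\chi$. Away from finitely many level sets of $f$, the function $T_n(f)$ is locally $\pm f$ plus a constant. By Lemma \ref{L:calc}(b),(c), the measure $\Gamma(f_n)$ therefore equals $\Gamma(f)$ on $\{\chi>1/n\}$, vanishes on $\{\chi=0\}$, and is at most $\Gamma(f)+\Gamma(\chi)$ on $\{0<\chi\le1/n\}$. Hence $\sE(f_n)\to\Gamma(f)(\{\chi>0\})$, and the same holds for $\sE'$. So the inequalities hold on the sets $\{\chi>0\}$, and by regularity of the measures on all Borel sets.
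\end{proof}

For a relatively compact open set $\Omega$ and a Borel set $E\subset\Omega$, put
\[
\Cp_\Omega(E)=\inf\{\sE(f):f\in\sF,\ f\ge1\text{ on }E,\ f=0\text{ on }\sX\setminus\Omega\}.
\]
This increases with $E$, decreases with $\Omega$, and is finite if $\overline E\subset\Omega$. It is finitely subadditive in $E$ by Lemma \ref{L:calc}(c).

By Mazur's lemma and (A4), $\sE$ attains its infimum on any non-empty convex subset of $\sF$ which is bounded and relatively closed in $L^p$. In particular a finite capacity is attained by a function with values in $[0,1]$. We call any such function a \emph{potential} of $E$ in $\Omega$.

\begin{lemma}\label{L:comp}
Let $u$ be a $Q$-quasisuperminimizer in $U$. Let $g\in\Fl(U)$ be bounded, with $g\le u$ off a compact set $S\subset U$. Then $w=(g-u)_+$, extended by zero, lies in $\sF$, and $\sE(w)\le2^pQ\,\Gamma(g)(U)$.
\end{lemma}

\begin{proof}
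Choose $S\subset V\Subset U$ and $h\in\sF$ equal to $g-u$ on $V$. Let $\chi$ be $\|g-u\|_\infty$ times a cutoff for $S$ in $V$. Then $f=h\wedge\chi$ equals $g-u$ on $V$, and $f_+=w$. By Lemma \ref{L:calc}(d) there are $f_n\in\sC$ with $f_n\le\chi$ and $f_n\to f$ in $\sF$.

Let $\vp_n=(f_n-1/n)_+$ and $S_n=\supp\vp_n\subset V$. The continuous function $\vp_n-f_n$ is constant on $S_n$, so $\Gamma(\vp_n-f_n)(S_n)=0$. On $V$ we have $u+\vp_n=g+(f_n-f)+(\vp_n-f_n)$. Therefore
\[
\sE(\vp_n)^{1/p}\le(1+Q^{1/p})\,\Gamma(u+\vp_n)(S_n)^{1/p}\le2Q^{1/p}\big(\Gamma(g)(U)^{1/p}+\sE(f_n-f)^{1/p}\big).
\]
Since $\vp_n\to w$ in $L^p$, (A4) completes the proof.
\end{proof}

\begin{lemma}\label{L:log}
Let $u\ge0$ be a $Q$-quasisuperminimizer in $U$, let $V\Subset\Omega\Subset U$, and let $t>0$.
\begin{enumerate}[\rm(a)]
\item $\Gamma(u\wedge t)(V)\le2^pQt^p\Cp_\Omega(V)$.
\item For each integer $N\ge1$ there is $\ell\in\Fl(U)$ with $\ell=0$ on $\{u\le t\}$, $\ell=1$ on $\{u\ge2^Nt\}$, and $\Gamma(\ell)(V)\le8^pQN^{1-p}\Cp_\Omega(V)$.
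\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use Lemma \ref{L:comp} with $g=t\phi$, where $\phi$ is a potential of $V$ in $\Omega$. On $V$ we have $w=t-u\wedge t$.

(b) Let $\ell_0=(0\vee\log_2(u/t))\wedge N$. By Lemma \ref{L:calc}(e), $\Gamma(\ell_0)\le\sum_{j=1}^N\Gamma((\ell_0\wedge j)\vee(j-1))$. The $j$-th function here is a $4(2^jt)^{-1}$-Lipschitz function of $u\wedge2^jt$. So (a) gives $\Gamma(\ell_0)(V)\le8^pQN\Cp_\Omega(V)$. Take $\ell=\ell_0/N$.
\end{proof}

\section{Consequences of EHI}\label{S:3}

\begin{definition}\label{D:cond}
Let $A_1\ge4$ and $C_1\ge2$. Each condition below is required for all balls $B$ with $A_1B$ admissible, and all $f\in\sF$.
\begin{description}
\item{(CD)} \emph{Capacity doubling.} $\Cp_\Omega(2B)\le C_1\Cp_\Omega(B)$ for all relatively compact open $\Omega\supset A_1B$.
\item{(CP)} \emph{Capacitary Poincar\'e inequality.}
\[
\min\big\{\Cp_{A_1B}(B\cap\{f\le0\}),\ \Cp_{A_1B}(B\cap\{f\ge1\})\big\}\le C_1\Gamma(f)(A_1B).
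\]
\item{(LI)} \emph{Local irreducibility.} If $\Gamma(f)(A_1B)=0$, then $f$ is constant on $B$.
\end{description}
\end{definition}

All three conditions persist when $A_1$ and $C_1$ are increased. The last two apply to $f\in\Fl(U)$ whenever $A_1B\Subset U$.

\begin{lemma}\label{L:null}
Assume {\rm(LI)}. Let $A_1B$ be admissible, $\Omega\supset A_1B$ and $E\subset B$. If $\Cp_\Omega(E)=0<\Cp_\Omega(B)$, then $m(E)=0$.
\end{lemma}

\begin{proof}
A potential of $E$ has zero energy, so it is constant on $B$. If $m(E)>0$ the constant is $1$, which forces $\Cp_\Omega(B)=0$.
\end{proof}

\begin{proposition}\label{P:CP}
The EHI implies {\rm(LI)} and {\rm(CP)}, with constants $A_0:=4/\delta_H$ and $(4C_H)^p$.
\end{proposition}

\begin{proof}
Let $A_0B$ be admissible and put $\Omega=\delta_H^{-1}B$. If $\Gamma(f)(A_0B)=0$, then $(f-t)_+\wedge1$ is harmonic in $\Omega$ for every $t$. By the EHI, either $f\le t$ on $B$ or $f>t$ on $B$. This proves (LI).

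For (CP) we may assume $0\le f\le1$. Let $h$ minimize $\sE$ among the functions in $\sF$ which have values in $[0,1]$ and equal $f$ off $\Omega$. By (A2) it also minimizes without the restriction on the values, so it is harmonic in $\Omega$. Since $\Gamma(h)=\Gamma(f)$ off $\overline\Omega$, we have $\Gamma(h)(\overline\Omega)\le\Gamma(f)(\overline\Omega)$. Hence
\[
\sE(f-h)\le2^p\,\Gamma(f)(A_0B).
\]
If $h\le1/2$ on $B$, then $2(f-h)\ge1$ on $B\cap\{f\ge1\}$. Otherwise the EHI gives $h\ge1/(2C_H)$ on $B$, and then $2C_H(h-f)\ge1$ on $B\cap\{f\le0\}$. Both functions vanish off $\Omega$, so (CP) follows.
\end{proof}

In the linear theory, (CD) comes from the symmetry of the Green function, which is not available here. Annuli may also be disconnected. We therefore treat their pieces one at a time.

\begin{proposition}\label{P:CD}
If $(\sX,d)$ is doubling, the EHI implies {\rm(CD)}, with constants depending only on $p,N_{\sX},C_H,\delta_H$.
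\end{proposition}

\begin{proof}
Rescale the metric so that $B=B(x,1)$. Write $B_t=B(x,t)$, $Z_t=B_t\setminus B_{1/2}$ and $\rho=\delta_H/4$. Call two points of $Z_t$ \emph{$t$-equivalent} if they are joined by a finite chain in $Z_t$ with steps of length less than $\rho$.

For $t\ge2$ let $n(t)$ be the number of $t$-classes which meet $Z_2$. Points in different classes are at distance at least $\rho$, so doubling gives a bound $n(t)\le N_1$. Also $n(t)$ is non-increasing. Hence there is $R\in[2A_0+1,2A_0+2N_1+1]$ with $n(R)=n(R+2)$. For this $R$, any two $(R+2)$-equivalent points of $Z_2$ are $R$-equivalent.

Set $A_1=2A_0+2N_1+3$. Suppose that $B_{A_1}$ is admissible and contained in $\Omega$. We may assume $\Cp_\Omega(B_2)>0$. Let $f$ be a potential of $B_1$ in $\Omega$, and let $g$ be a potential of $B_{1/4}$ in $B_{R+1}$. Then $g$ is a $1$-quasisuperminimizer in $B_{R+1}$, and it is harmonic in $B(y,1/4)$ for each $y\in Z_R$.

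\smallskip\noindent\emph{Step 1: $g>0$ on $B_2$.}
Apply Lemma \ref{L:log}(b) to $g$, with $t=2^{-N}$ and the sets $B_{2A_0}\Subset B_R$. Insert the resulting $\ell$ in Proposition \ref{P:CP} for the ball $B_2$, and let $N\to\infty$. We find that one of the sets $B_2\cap\{g=0\}$ and $B_{1/4}$ has zero capacity in $B_{2A_0}$, and hence in $\Omega$. By Lemma \ref{L:null} that set is $m$-null, so it is the first.

\smallskip\noindent\emph{Step 2: chaining.}
Let $V$ be an $(R+2)$-class which meets $Z_2$. Any $y,y'\in V\cap Z_2$ are joined by a chain in $Z_R$. In a shortest chain, non-consecutive points are at distance at least $\rho$, so doubling bounds its length. The EHI along this chain gives $\sup_{B(y,\rho)}g\le C\inf_{B(y',\rho)}g$. Together with Step 1, this yields a number $a_V>0$ such that $g_V=g/a_V$ satisfies
\begin{equation}\label{e:gV}
C^{-1}\le g_V\le1\quad\text{on }V\cap Z_2 .
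\end{equation}

\smallskip\noindent\emph{Step 3: enlarging $f$.}
Let $w=(g_V-f)_+1_V$. By \eqref{e:gV}, $w=0$ on $B_1$. So $w$ vanishes off the compact set $S=\overline{V\cap(B_{R+1}\setminus B_1)}$. The open $\rho$-neighbourhood $O$ of $S$ lies in $Z_{R+2}$, and hence in $V$. Thus $w=(g_V-f)_+$ on $O$, and $w\in\sF$ by Lemma \ref{L:calc}(a).

On $O$ we have $f+w=f\vee g_V$ and $g_V-w=f\wedge g_V$. Lemma \ref{L:calc}(c) on $O$, and (A3) off $S$, give
\[
\sE(f+w)+\sE(g_V-w)\le\sE(f)+\sE(g_V).
\]
The function $g-a_Vw$ competes in the problem defining $g$, so $\sE(g_V-w)\ge\sE(g_V)$. Hence $\sE(f+w)\le\sE(f)$. Now $f+w$ vanishes off $\Omega$ and is at least $C^{-1}$ on $V\cap Z_2$, so $\Cp_\Omega(V\cap Z_2)\le C^p\sE(f)$. Summing over $V$ gives $\Cp_\Omega(B_2)\le(1+N_1C^p)\Cp_\Omega(B_1)$.
\end{proof}

\section{From capacities to the Harnack inequality}\label{S:4}

\begin{assumption}\label{A:main}
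The $p$-MMD space $(\sX,d,m,\sE,\sF)$ is doubling and satisfies (CD), (CP) and (LI) with constants $A_1,C_1$.
\end{assumption}

This assumption is in force throughout the section, and unless stated otherwise constants depend only on $p,N_{\sX},A_1,C_1$. We set
\[
A=2A_1,\qquad\Lambda=2A^2,\qquad\gamma=\log_2C_1,\qquad\kappa(E;B)=\Cp_{AB}(E\cap B),\qquad\kappa(B)=\kappa(B;B).
\]
In Lemmas \ref{L:balls}--\ref{L:growth}, $B=B(x,r)$ is a ball with $\Lambda B$ admissible.

\begin{lemma}\label{L:balls}
\begin{enumerate}[\rm(a)]
\item There is $c_1>0$ such that $\Cp_{AB}(B(y,sr))\ge c_1s^\gamma\kappa(B)$ for $y\in B$ and $0<s\le1$. If $s\le1/2$, then also $\kappa(B(y,sr))\ge c_1s^\gamma\kappa(B)$.
\item $\kappa(AB)\le C\kappa(B)$.
\item If $\kappa(B)=0$, then every quasiminimizer in $\Lambda B$ is constant on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $B\subset B(y,2r)$ and $B(y,A_1r)\subset AB$. Apply (CD), with $\Omega=AB$, to the balls $B(y,2^{-j}r)$, $j\ge0$. This gives the first bound with $c_1=C_1^{-2}$. For the second, note that $B(y,Asr)\subset AB$.

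(b) The proof of (a) used only that $AB$ is admissible, so it applies to $AB$ in place of $B$. Thus $c_1A^{-\gamma}\kappa(AB)\le\Cp_{A^2B}(B)\le\kappa(B)$.

(c) We may assume $u\ge0$. By (b) and Lemma \ref{L:log}(a) with $t$ large, $\Gamma(u)(AB)=0$. Now use (LI).
\end{proof}

The next lemma localizes the capacity of a small set.

\begin{lemma}\label{L:local}
There are $c_2>0$ and $C_2\ge1$ with the following property. Let $\kappa(B)>0$ and $0<s\le1$. Let $S\subset B$ be Borel, $W=\{y:d(y,S)<A_1sr\}$ and $f\in\Fl(\Lambda B)$. If
\[
\Cp_{AB}(W\cap\{f>0\})+\Gamma(f)(W)\le c_2s^\gamma\kappa(B),
\]
then $\Cp_W(S\cap\{f\ge1\})\le C_2\Gamma(f)(W)$.
\end{lemma}

\begin{proof}
Take $c_2=c_1/(C_1+2)$. Let $\{y_i\}$ be a maximal $sr$-separated subset of $S$, and put $B_i=B(y_i,sr)$. These finitely many balls cover $S$. The balls $A_1B_i$ lie in $W\subset AB$, and have bounded overlap by doubling. By subadditivity and Lemma \ref{L:balls}(a),
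\[
\Cp_{A_1B_i}(B_i\cap\{f\le0\})\ge\Cp_{AB}(B_i)-\Cp_{AB}(B_i\cap\{f>0\})\ge(c_1-c_2)s^\gamma\kappa(B)>C_1\Gamma(f)(W).
\]
So it is the other capacity in (CP) that is small: $\Cp_{A_1B_i}(B_i\cap\{f\ge1\})\le C_1\Gamma(f)(A_1B_i)$. Sum over $i$.
\end{proof}

We now come to the iteration. Given a function $z$, a level $k$ and $\frac12\le t'<t\le1$, a \emph{barrier for $(k,t',t)$} is a function $e\in\sF$ with $0\le e\le1$ such that, for some $t'\le\sigma<\tau\le t$,
\begin{equation}\label{e:barrier}
e=0\ \text{ on }t'B,\qquad e=1\ \text{ on }\{z>k\}\cap(\tau B\setminus\sigma B).
\end{equation}

\begin{lemma}\label{L:iter}
For each $b\ge(p+1)\gamma$ there are $\eps(b),C(b)>0$ with the following property. Let $\kappa(B)>0$, $z\in\Fl(\Lambda B)$, $D\ge1$ and $\eta\ge0$. Let $G:[0,1]\times[\frac12,1]\to[0,\infty)$ be non-increasing in its first variable, with $G(k,t)\ge\Gamma((z-k)_+)(tB)$. Suppose that
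\begin{equation}\label{e:hyp}
G(k',t')\le D\,\sE(e)+\frac{\eta}{k'-k}\,G(k,t)
\end{equation}
whenever $k<k'$, $t'<t$ and $e$ is a barrier for $(k,t',t)$. If
\begin{equation}\label{e:start}
\kappa(\{z>0\};B)+G(0,1)\le\eps(b)D^{-\gamma}\kappa(B),
\end{equation}
then $\Cp_{AB}(\frac12B\cap\{z\ge1\})\le C(b)\eta^b\kappa(B)$. If $\eta=0$, then $z<1$ on $\frac12B$.
\end{lemma}

\begin{proof}
Let $\lambda=2^{-b}$, $k_n=1-2^{-n}$, $k_n'=k_n+2^{-n-2}$ and $t_n=\frac12+2^{-n-1}$. Define
\[
a_n=\frac{\Cp_{AB}(t_nB\cap\{z>k_n\})}{\kappa(B)},\qquad g_n=\frac{2^{np}G(k_n,t_n)}{\kappa(B)},
\]
\[
N_n=\big\lceil2^{p+1}2^{(n+2)p}C_2D/\lambda\big\rceil,\qquad s_n=\frac{2^{-n-2}}{3A_1N_n}.
\]
As $b\ge(p+1)\gamma$, there is $c(b)>0$ with $c_2s_n^\gamma\ge c(b)D^{-\gamma}\lambda^n$ for all $n$.

Suppose that for some $n$
\begin{equation}\label{e:ind}
a_n+4^pg_n\le c(b)D^{-\gamma}\lambda^n.
\end{equation}
Put $f=2^{n+2}(z-k_n)_+$. Then $\Gamma(f)(t_nB)\le4^pg_n\kappa(B)$, and $f\ge1$ on $\{z>k_n'\}$. By \eqref{e:ind}, Lemma \ref{L:local} applies to $f$, with $s=s_n$, for every $S$ whose neighbourhood $W$ lies in $t_nB$. Taking $S=t_{n+1}B$ gives
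\begin{equation}\label{e:an}
a_{n+1}\le4^pC_2g_n .
\end{equation}

Next divide $[t_{n+1},t_n]$ into $N_n$ intervals of length $3A_1s_n$. The corresponding annuli are disjoint. So one of them, $T=(\theta+3A_1s_n)B\setminus\theta B$, satisfies $\Gamma(f)(T)\le4^pg_n\kappa(B)/N_n$. Let $S=(\theta+2A_1s_n)B\setminus(\theta+A_1s_n)B$, so that $W\subset T$. A potential $e$ of $S\cap\{z>k_n'\}$ in $W$ is a barrier for $(k_n',t_{n+1},t_n)$. (If $S$ is empty, take $e=0$.) Lemma \ref{L:local} gives $\sE(e)\le4^pC_2g_n\kappa(B)/N_n$. By \eqref{e:hyp} with $k=k_n'$ and $k'=k_{n+1}$,
\begin{equation}\label{e:gn}
g_{n+1}\le2^p\Big(\frac{2^{(n+2)p}C_2D}{N_n}+2^{n+2}\eta\Big)g_n\le\Big(\frac\lambda2+2^{n+p+2}\eta\Big)g_n .
\end{equation}

Choose $\eps(b)$ so that $4^p(C_2/\lambda+1)\eps(b)=c(b)$, and put $\eps=\eps(b)D^{-\gamma}$. The bounds
\begin{equation}\label{e:decay}
g_n\le\eps\lambda^n,\qquad a_n\le4^pC_2\eps\lambda^{n-1}
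\end{equation}
hold for $n=0$ by \eqref{e:start}, and they imply \eqref{e:ind}. By \eqref{e:an} and \eqref{e:gn} they pass from $n$ to $n+1$ as long as $2^{n+p+3}\eta\le\lambda$.

For every $n$, the capacity we wish to estimate is at most $a_n\kappa(B)$. If $\eta=0$ it therefore vanishes, and Lemma \ref{L:null} gives the last assertion. If $\eta>0$, take the least $n\ge0$ with $2^{n+p+3}\eta>\lambda$. Then \eqref{e:decay} holds, and $\lambda^n=2^{-nb}\le(2^{p+3}\eta/\lambda)^b$.
\end{proof}

\begin{lemma}\label{L:growth}
There is $\eps_0>0$ with the following property. Let $\kappa(B)>0$, let $u$ be a $Q$-quasiminimizer in $\Lambda B$, and let $k\in\bR$. If $\kappa(\{u>k\};B)\le\eps_0Q^{-\gamma-1}\kappa(B)$, then
\[
\sup_{\frac12B}u\le k+\tfrac12\sup_{\Lambda B}(u-k)_+ .
\]
\end{lemma}

\begin{proof}
We may assume that $M=\sup_{\Lambda B}(u-k)_+>0$. Put $z=2(u-k)/M$, so that $z\le2$, and let $G(l,t)=\Gamma((z-l)_+)(tB)$.

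Let $e$ be a barrier for $(l,t',t)$, with $\sigma,\tau$ as in \eqref{e:barrier}. Then $z\le l+2e$ on $\tau B\setminus\sigma B$. Lemma \ref{L:comp}, applied to $-z$ in $\tau B$, shows that $(z-l-2e)_+1_{\tau B}$ has energy at most $4^pQ\sE(e)$. This function equals $(z-l)_+$ on $t'B$. So \eqref{e:hyp} holds with $D=4^pQ$ and $\eta=0$.

Let $f$ be a potential of $B\cap\{z>0\}$ in $AB$. Lemma \ref{L:comp} in $\Lambda B$ shows that $(z-2+2f)_+$ has energy at most $4^pQ\sE(f)$. This function equals $z_+$ on $B$. Hence
\[
\kappa(\{z>0\};B)+G(0,1)\le(1+4^pQ)\,\eps_0Q^{-\gamma-1}\kappa(B).
\]
For small $\eps_0$ this gives \eqref{e:start} with $b=(p+1)\gamma$. By Lemma \ref{L:iter}, $z<1$ on $\frac12B$.
\end{proof}

Let $B_0=B(x_0,r_0)$ be a ball with $\Lambda B_0$ admissible and $\kappa(B_0)>0$. By a \emph{sub-ball} of $B_0$ we mean a ball $B=B(y,r)$ with $y\in B_0$ and $r\le r_0/2$. Then $\Lambda B$ is admissible and contained in $\Lambda B_0$, and $\kappa(B)>0$ by Lemma \ref{L:balls}(a). The same lemma shows that, for any function $u$,
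\begin{equation}\label{e:quarter}
\Cp_{AB}(\tfrac12B\cap\{u>k\})<c_14^{-\gamma}\kappa(B)\quad\Longrightarrow\quad\inf_{\frac14B}u\le k .
\end{equation}

\begin{proposition}\label{P:abs}
There is $\eps_1>0$, smaller than both $\eps_0$ and $c_14^{-\gamma}$, with the following property. Let $B_0$ be as above, let $u\ge0$ be a $Q$-quasiminimizer in $\Lambda B_0$, and let $\beta,H\ge1$. Suppose that every sub-ball $B$ satisfies
\begin{align}
\inf_{\frac14B}u&\le2^\beta\inf_{\frac12B}u,\label{e:i}\\
\Cp_{AB}\big(\tfrac12B\cap\{u>H\textstyle\inf_{\frac12B}u\}\big)&\le\eps_1(Q\beta)^{-\gamma-1}\kappa(B).\label{e:ii}
\end{align}
Then $\sup_{\frac1{16}B_0}u\le4\cdot8^\beta H\inf_{\frac1{16}B_0}u$.
\end{proposition}

\begin{proof}
Put $R=r_0/8$ and $\mu=\inf_{B(x_0,R)}u$. On $B(x_0,R)$ define $w=(R-d(x_0,\cdot))^\beta$, and let $T=\sup_{B(x_0,R)}wu$, which is finite.

Fix $y\in B(x_0,R)$. Let $\rho=R-d(x_0,y)$, $B=B(y,2\rho)$ and $k=H\inf_{\frac12B}u$. Since $B(y,2R)\supset B(x_0,R)$, repeated use of \eqref{e:i} gives
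\begin{equation}\label{e:k}
k\le H(4R/\rho)^\beta\mu .
\end{equation}

Let $s=(20\Lambda\beta)^{-1}$ and $B'=sB$. Let $f_0$ be a potential of $\frac12B\cap\{u>k\}$ in $AB$, and put $f=(2f_0-1)_+$. Both $\Cp_{AB}(\{f>0\})$ and $\sE(f)$ are at most $2^p\sE(f_0)$. By \eqref{e:ii},
\[
\sE(f_0)\le\eps_1(20\Lambda)^\gamma Q^{-\gamma-1}s^\gamma\kappa(B).
\]
If $\eps_1$ is small, Lemma \ref{L:local} applies with $S=B'$, for which $W\subset AB'$. Together with Lemma \ref{L:balls}(a) it yields
\[
\kappa(\{u>k\};B')\le2^pC_2\sE(f_0)\le C\eps_1Q^{-\gamma-1}\kappa(B').
\]
Choose $\eps_1$ so that also $C\eps_1\le\eps_0$. Then Lemma \ref{L:growth} gives $u\le k+\frac12\sup_{\Lambda B'}u$ on $\frac12B'$.

On $\Lambda B'=B(y,\rho/(10\beta))$ we have $\frac9{10}\rho^\beta\le w\le\frac65\rho^\beta$. Using \eqref{e:k}, we obtain
\[
wu\le\tfrac65H(4R)^\beta\mu+\tfrac23T\quad\text{on }\tfrac12B'.
\]
Countably many of the balls $\frac12B'$ cover $B(x_0,R)$, so $T\le4H(4R)^\beta\mu$. Finally $w\ge(R/2)^\beta$ on $\frac1{16}B_0$.
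\end{proof}

\begin{theorem}\label{T:qm}
Let $\delta=(16\Lambda)^{-1}$. There are $C,a>0$ such that each non-negative $Q$-quasiminimizer $u$ in an admissible ball $B_*$ satisfies $\sup_{\delta B_*}u\le\exp(CQ^a)\inf_{\delta B_*}u$. Moreover, every quasiminimizer has a continuous version.
\end{theorem}

\begin{proof}
Write $B_*=\Lambda B_0$. By Lemma \ref{L:balls}(c) we may assume $\kappa(B_0)>0$. Adding a small constant, we may assume $\inf u>0$. Let $B$ be a sub-ball and put $t=3\inf_{\frac12B}u$. Then
\begin{equation}\label{e:big}
\kappa(\{u<t\};B)>\eps_0Q^{-\gamma-1}\kappa(B).
\end{equation}
Indeed, otherwise Lemma \ref{L:growth} for $-u$ and $k=-t$ would give $\inf_{\frac12B}u\ge t/2$.

Apply Lemma \ref{L:log}(b) with $V=AB$ and $\Omega=A^2B$, and then (CP) and Lemma \ref{L:balls}(b). This gives, for all $N\ge1$,
\[
\min\big\{\kappa(\{u\le t\};B),\ \kappa(\{u\ge2^Nt\};B)\big\}\le C_3QN^{1-p}\kappa(B).
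\]
For $0<\theta\le\eps_0Q^{-\gamma-1}$ let $N(\theta)$ be the least integer $N\ge1$ with $C_3QN^{1-p}\le\theta$. In view of \eqref{e:big},
\[
\kappa\big(\{u>2^{N(\theta)+2}\textstyle\inf_{\frac12B}u\};B\big)\le\theta\kappa(B).
\]
By \eqref{e:quarter}, \eqref{e:i} holds with $\beta=N(\eps_1Q^{-\gamma-1})+2$. Then \eqref{e:ii} holds with $\log_2H=N(\eps_1(Q\beta)^{-\gamma-1})+2$. Both $\beta$ and $\log_2H$ are at most $CQ^a$ for suitable $C$ and $a$. Proposition \ref{P:abs} gives the Harnack inequality.

Applying it to $u-\inf u$ and $\sup u-u$ on small balls shows that the essential oscillation of a quasiminimizer on $B(y,s)$ tends to $0$ as $s\to0$, for every $y$ in its domain. Hence it has a continuous version.
\end{proof}

\section{The sharp constant and stability}\label{S:5}

The bound in Theorem \ref{T:qm} uses only quasiminimality. For true minimizers we can do better by working with $\log u$. The following form of Moser's logarithmic estimate holds in any $p$-MMD space; we give a proof because the energy need not be differentiable.

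\begin{lemma}\label{L:moser}
Let $u$ be continuous and harmonic in $U$ with $\inf_Uu>0$, and put $v=\log u$. Let $\omega\in C^1(\bR)$ with $0\le\omega\le1$, and let $V_1\subset V_2\Subset U$ be open. Let $\phi\in\sF$ satisfy $0\le\phi\le1$, $\phi=1$ on $V_1$, and $\phi=0$ off a compact subset of $V_2$. Then, with $C_p$ depending only on $p$,
\[
\int_{V_1}\omega(v)\,d\Gamma(v)\le C_p\int_{V_2}\omega(v)\,d\Gamma(\phi)+C_p\int_{V_2}\omega'(v)_+\,d\Gamma(v).
\]
\end{lemma}

\begin{proof}
First let $\phi$ be any function in $\sF\cap C_c(V_2)$ with $0\le\phi\le1$. On $V_2$ put $\nu=\Gamma(u)+\Gamma(\phi)$, and write $|Df|=(d\Gamma(f)/d\nu)^{1/p}$ when $\Gamma(f)\ll\nu$. We use two rules, valid $\nu$-a.e.:
\[
|D(f+g)|\le|Df|+|Dg|,\qquad|D\Phi(f)|\le|\Phi'(f)|\,|Df|\quad(f\text{ continuous},\ \Phi\in C^1).
\]
The first follows from (A1), applied to the Borel subsets of $\{|Df|\le q,|Dg|\le q'\}$ for rational $q,q'$. The second follows from (A2) and (A3), applied on the open sets $\{f\in I\}$ for short open intervals $I$. It is an equality if $\Phi'$ does not vanish, as one sees from $\Phi^{-1}$. In particular $|Du|=u|Dv|$.

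Let $\zeta=\phi^p$. Let $\psi>0$ be $C^1$ on $(0,\infty)$, and let $\Psi$ be a primitive of $1/\psi$. For small $\eps>0$ define $u_\eps=\Psi^{-1}(\Psi(u)+\eps\zeta)$. Then $u_\eps-u\in\sF\cap C_c(V_2)$, and
\[
|Du_\eps|\le\psi(u_\eps)\Big(\frac{|Du|}{\psi(u)}+\eps|D\zeta|\Big)=|Du|+\eps\big(\zeta\psi'(u)|Du|+\psi(u)|D\zeta|\big)+o(\eps).
\]
The error is uniform, since $|Du|$ and $|D\zeta|$ are bounded. Harmonicity gives $\Gamma(u)(V_2)\le\Gamma(u_\eps)(V_2)$, so
\[
0\le\int\big(\zeta\psi'(u)|Du|^p+\psi(u)|Du|^{p-1}|D\zeta|\big)\,d\nu .
\]
By adding small constants to $\psi$, this extends to $\psi\ge0$. The choice $\psi(t)=t^{1-p}\omega(\log t)$ yields
\[
(p-1)\int\phi^p\omega(v)|Dv|^pd\nu\le\int\phi^p\omega'(v)|Dv|^pd\nu+p\int\omega(v)\phi^{p-1}|Dv|^{p-1}|D\phi|\,d\nu .
\]
Young's inequality now bounds $\int\phi^p\omega(v)\,d\Gamma(v)$ by the right side of the claimed estimate.

For $\phi$ as in the statement, fix a compact $S\subset V_1$. There are cutoffs $\chi_1\le\phi\le\chi_2$ supported in $V_2$, with $\chi_1=1$ on $S$. By Lemma \ref{L:calc}(d) there are $\phi_n\in\sC$ with $\chi_1\le\phi_n\le\chi_2$ and $\phi_n\to\phi$ in $\sF$. By (A1), $\Gamma(\phi_n)\to\Gamma(\phi)$ on every Borel set. Apply the first part to $\phi_n$, let $n\to\infty$, and let $S$ increase to $V_1$.
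\end{proof}

\begin{theorem}\label{T:sharp}
Suppose that Assumption \ref{A:main} holds. Let $(\sX,d,m,\sE',\sF)$ be a $p$-MMD space with $\sE\le\sE'\le K\sE$. Then it satisfies the EHI with constants $\delta=(16\Lambda)^{-1}$ and $\exp(CK^{1/p})$, where $C$ depends only on $p,N_{\sX},A_1,C_1$.
\end{theorem}

\begin{proof}
All capacities and potentials below refer to $\sE$. Let $u\ge0$ be $\sE'$-harmonic in an admissible ball $\Lambda B_0$. By Lemma \ref{L:dom}, $u$ is a $K$-quasiminimizer of $\sE$, so by Theorem \ref{T:qm} we may take it to be continuous. As before, we may assume that $\kappa(B_0)>0$ and $\inf u>0$. Put
\[
v=\log u,\qquad L=C_4K^{1/p},\qquad b=(p+1)(\gamma+1)+1,
\]
where $C_4\ge2$ is a large constant, independent of $K$. Fix a sub-ball $B=B(x,r)$.

\smallskip\noindent\emph{Step 1: the initial estimate.}
Apply Lemma \ref{L:moser} to $\sE'$, with $\omega\equiv1$ and $\phi$ a potential of $AB$ in $A^2B$. By Lemma \ref{L:balls}(b),
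\begin{equation}\label{e:logv}
\Gamma(v)(AB)\le\Gamma'(v)(AB)\le CK\kappa(B).
\end{equation}
Let $\mu=\sup\{t:\kappa(\{v\ge t\};B)\ge\frac12\kappa(B)\}$. By subadditivity, each of the two sets $\{\pm(v-\mu)\le1\}$ has $\kappa(\cdot\,;B)\ge\frac12\kappa(B)$. Fix a sign, and define
\[
z=\pm\frac{v-\mu}{L}-1,\qquad G(k,t)=\Gamma'(z)(tB\cap\{z>k\}).
\]
Then $G(k,t)\ge\Gamma((z-k)_+)(tB)$, by Lemma \ref{L:calc}(b).

The set $\{2z+1\le0\}$ contains $\{\pm(v-\mu)\le1\}$. By \eqref{e:logv}, $\Gamma(2z+1)(AB)\le CC_4^{-p}\kappa(B)$. So for large $C_4$, (CP) applied to $2z+1$ bounds the capacity of $B\cap\{z\ge0\}$. We obtain
\[
\kappa(\{z>0\};B)+G(0,1)\le CC_4^{-p}\kappa(B)\le\eps(b)\kappa(B).
\]

\smallskip\noindent\emph{Step 2: verification of \eqref{e:hyp}.}
Let $k<k'$, and let $e$ be a barrier for $(k,t',t)$, with $\sigma,\tau$ as in \eqref{e:barrier}. Let $\chi$ be a cutoff for $\{d(x,\cdot)\le\sigma r\}$ in $\tau B$, and put $\phi=(\chi-e)_+$. Then $\phi=1$ on $t'B$, and $\phi$ vanishes off a compact subset of $tB$.

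Let $O=\{\sigma r<d(x,\cdot)<\tau r\}$. On the open set $O\cap\{z>k\}$ we have $\phi=0$. Also $\chi$ is constant near each point outside $O$. Therefore
\[
\Gamma'(\phi)(\{z>k\})\le\Gamma'(\chi-e)(\sX\setminus O)\le\sE'(e)\le K\sE(e).
\]
Choose $\omega_0\in C^1(\bR)$ which equals $0$ on $(-\infty,k]$ and $1$ on $[k',\infty)$, with $0\le\omega_0'\le2/(k'-k)$. Define $\omega$ so that $\omega(v)=\omega_0(z)$; then $\omega'(v)=\pm\omega_0'(z)/L$. Apply Lemma \ref{L:moser} with $V_1=t'B$ and $V_2=tB$, and divide by $L^p$. This gives
\[
G(k',t')\le C_pC_4^{-p}\sE(e)+\frac{\eta}{k'-k}G(k,t),
\]
where $\eta=2C_p/L$ for the plus sign and $\eta=0$ for the minus sign. For large $C_4$ this is \eqref{e:hyp} with $D=1$.

\smallskip\noindent\emph{Step 3: conclusion.}
Lemma \ref{L:iter}, for the two signs, gives
\[
v>\mu-2L\ \text{ on }\tfrac12B,\qquad\Cp_{AB}(\tfrac12B\cap\{v\ge\mu+2L\})\le CL^{-b}\kappa(B).
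\]
Put $H=e^{4L}$, $\beta=6L$ and $Q=K$. Then $\{u>H\inf_{\frac12B}u\}\subset\{v\ge\mu+2L\}$. Since $K\le L^p$, for large $C_4$ we have
\[
CL^{-b}\le CL^{-1}(KL)^{-\gamma-1}\le\eps_1(Q\beta)^{-\gamma-1}.
\]
So \eqref{e:ii} holds. As $H\le2^\beta$, \eqref{e:i} follows from \eqref{e:quarter}. Proposition \ref{P:abs} gives the Harnack inequality on $\frac1{16}B_0$ with constant $4\cdot8^{6L}e^{4L}\le\exp(CK^{1/p})$.
\end{proof}

We can now state the characterization of the EHI.

\begin{theorem}\label{T:char}
For a $p$-MMD space with doubling metric, the following are equivalent.
\begin{enumerate}[\rm(a)]
\item The EHI holds.
\item Conditions {\rm(CD)}, {\rm(CP)} and {\rm(LI)} hold.
\item For each $Q\ge1$, non-negative $Q$-quasiminimizers in admissible balls satisfy \eqref{e:ehi}, with a constant depending on $Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Propositions \ref{P:CP} and \ref{P:CD} give (a)$\Rightarrow$(b). Theorem \ref{T:qm} gives (b)$\Rightarrow$(c), and (a) is the case $Q=1$ of (c).
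\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Propositions \ref{P:CP} and \ref{P:CD}, Assumption \ref{A:main} holds with $A_1$ and $C_1$ depending only on $p,N_{\sX},C_H,\delta_H$. Now (a) is Theorem \ref{T:sharp}, and (b) is Theorem \ref{T:qm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:mfd}]
Take $\sF=W_0^{1,p}(M)$ and $\Gamma(f)=|\nabla f|^p\,d{\rm vol}$. Let $u$ be a bounded weak solution, $\vp$ a test function and $S=\supp\vp$. Then
\[
\int_S|\nabla u|^p\le\int_S\langle\mathcal A(\nabla u),\nabla(u+\vp)\rangle\le K\Big(\int_S|\nabla u|^p\Big)^{1-1/p}\Big(\int_S|\nabla(u+\vp)|^p\Big)^{1/p}.
\]
So $u$ is a $K^p$-quasiminimizer, and Theorem \ref{T:main}(b) applies.
\end{proof}

\section{Examples}\label{S:6}

\begin{example}\label{E:sharp}
The exponent $1/p$ in Theorem \ref{T:main}(a) is optimal for every $p$. On $\bR^2$, with $\sF=W^{1,p}(\bR^2)$, let
\[
\sE_K(f)=\int\big(|\partial_xf|^p+K|\partial_yf|^p\big)\,dx\,dy,\qquad K\ge1.
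\]
The energy $\sE=\int(|\partial_xf|^p+|\partial_yf|^p)\,dx\,dy$ satisfies the EHI by \cite{Se}, and $\sE\le\sE_K\le K\sE$. Let $h>0$ be the first Dirichlet eigenfunction of the $p$-Laplacian on $(-1,1)$, so that $-(|h'|^{p-2}h')'=\lambda_1h^{p-1}$. Define $\tau>0$ by $(p-1)\tau^p=K\lambda_1$.

Then $u(x,y)=e^{\tau x}h(y)$ solves the Euler--Lagrange equation of $\sE_K$ in the unit disc, so by convexity it is $\sE_K$-harmonic there. For each $\delta\in(0,1)$, the ratio of its supremum to its infimum on $B(0,\delta)$ is at least $e^{2\delta\tau}=\exp(c_p\delta K^{1/p})$.
\end{example}

\begin{example}
Condition (LI) cannot be omitted from Theorem \ref{T:char}. Let $\sX=\bR^3$, and let $m$ be Lebesgue measure plus a unit mass at the origin. Let $\sF$ consist of the functions in $W^{1,2}(\bR^3)$, with an arbitrary value assigned at the origin, and let $\Gamma(f)=|\nabla f|^2dx$. This is a $2$-MMD space; (A5) holds because points are polar for Brownian motion in $\bR^3$.

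The capacities are those of the Euclidean energy, so (CD) and (CP) hold. However $1_{\{0\}}$ is harmonic, and it violates both (LI) and the EHI.
\end{example}

\end{document}
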